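\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\theoremstyle{definition}
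\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Degree growth and superrigidity of birational actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every action of $\bG(F)$ by birational transformations of a complex variety, of any dimension, comes from an algebraic group action. Here $\bG$ is a simply connected simple group over a number field $F$. All isotropic groups are covered, including $\SL(2,\Q)$, as are the anisotropic groups of most types.

For a higher rank $S$-arithmetic group with Property FW and finite congruence kernel, the same holds up to finite index below an explicit dimension, which is a sum over the simple factors. This bound is optimal for $\SL(n)$ over the integers of a totally real field. The proofs combine Lyapunov exponents of the degree with a $p$-adic transcendence argument.

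\noindent{\it 2020 Mathematics Subject Classification. --- 14E07, 22E40, 37P20, 11J61}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be an irreducible complex projective variety of dimension $d\ge1$, and let $H$ be a very ample divisor. The \emph{degree} of $f\in\Bir(X)$ is the integer
$$\deg f=(f^*H\cdot H^{d-1}),$$
computed on a resolution of $f$. A \emph{birational action} of a group $\Gamma$ is a homomorphism of abstract groups $\rho\colon\Gamma\to\Bir(X)$.

Throughout, $F$ is a number field and $\bG$ is a simply connected, absolutely almost simple $F$-group. We write $\bG'$ for the $\Q$-group obtained by restriction of scalars. Thus $\bG(F)=\bG'(\Q)$, and $\bG'(\C)$ has one simple factor for each embedding of $F$ into $\C$. A birational action $\rho$ of a subgroup $\Gamma\subset\bG(F)$ will be called
\begin{enumerate}
\item \emph{bounded} if the degrees of the elements of $\rho(\Gamma)$ are bounded;
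\item \emph{algebraic} if some birational map $X\dashrightarrow Y$ conjugates it to the restriction of an algebraic action of $\bG'(\C)$ on a projective variety $Y$;
\item \emph{virtually algebraic} if it is algebraic on a subgroup of finite index.
\end{enumerate}
The superrigidity theorems of Bass--Milnor--Serre \cite{BMS} and Margulis \cite{Mar} say that the \emph{linear} representations of arithmetic groups of higher rank are virtually algebraic. We ask what remains true when the target is $\Bir(X)$.

\medskip

For surfaces, much is known \cite{De,Ca1,CC,Zh}. In particular, Blanc and D\'eserti \cite{BD} used their analysis of the sequences $\{\deg f^k\}$ to determine all embeddings of $\GL(2,\Q)$ into $\Bir(\p^2)$; each one is algebraic on $\SL(2,\Q)$. These works rely on tools specific to dimension~$2$.

In higher dimension, the known classification results concern varieties whose dimension is close to the smallest possible one. Cantat \cite{Ca2} treated actions of $\mathrm{PGL}(n,\C)$ in dimension $n-1$, and Urech \cite{Ur} treated algebraic homomorphisms between Cremona groups of consecutive ranks. Cantat and Xie \cite{CX} proved that a subgroup of finite index of $\SL(n,\Z)$, $n\ge3$, has no faithful birational action in dimension less than $n-1$, and only projective ones in dimension $n-1$. They also obtained dimension bounds for other lattices. For regular actions on compact K\"ahler manifolds, see \cite{CZ}.

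Our main result has no hypothesis on $X$ (\S\ref{Sub:rational}):

\begin{theoalph}\label{ThmA}
Assume that $\bG$ is isotropic over $F$, or is of type $B_n$ $(n\ge2)$, $C_n$ $(n\ge2)$, $D_n$ $(n\ge5)$, $E_7$, $E_8$, $F_4$ or $G_2$. Then every birational action of $\bG(F)$, on a variety of any dimension, is algebraic.
\end{theoalph}

This applies to $\SL(n,\Q)$ for all $n\ge2$. It also applies to the rational points of the compact group $\mathrm{Spin}(5)$, which contain no non-trivial unipotent element. For the anisotropic groups of the remaining types we obtain only a conditional statement: their actions are virtually algebraic if Serre's congruence subgroup conjecture holds for them.

\medskip

The statement is false for arithmetic groups, since $\SL(n,\Z)$ acts on $(\C^*)^n$ by monomial maps of unbounded degree. However, an unbounded action requires a definite number of dimensions for each simple factor.

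Let $S$ be a finite set of places of $F$ containing the archimedean ones, and let $S'\subset S$ consist of the places at which $\bG$ is isotropic. A subgroup $\Gamma\subset\bG(F)$ commensurable with $\bG(\cO_S)$ is called \emph{$S$-arithmetic}. It is a lattice in $\prod_{v\in S'}\bG(F_v)$, and it has \emph{higher rank} if the $F_v$-ranks of $\bG$, for $v\in S'$, add up to at least~$2$.

For $v\in S'$, let $m_v$ be the least cardinality of the orbit of a non-zero vector under the Weyl group of the relative root system of $\bG$ over $F_v$:
$$\begin{array}{c|ccccccc}
\text{root system}&A_r&B_r,\ C_r,\ BC_r,\ D_r&G_2&F_4&E_6&E_7&E_8\\ \hline
m_v&r+1&2r&6&24&27&56&240
\end{array}$$
Recall that a group has \emph{Property FW} if all its actions on $\mathrm{CAT}(0)$ cube complexes have bounded orbits; this follows from Property (T). We prove in Section~\ref{Sec:lattices}:

\begin{theoalph}\label{ThmB}
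Let $\Gamma$ be an $S$-arithmetic group of higher rank, with Property FW and finite congruence kernel. If $\rho\colon\Gamma\to\Bir(X)$ is not virtually algebraic, then
\begin{enumerate}
\item $\dim X\ge\sum_{v\in S'}m_v$;
\item the largest degree of an element of word length at most $n$ grows exponentially with~$n$.
\end{enumerate}
\end{theoalph}

The bound in (1) cannot be improved in general (\S\ref{Sub:sharp}):

\begin{theoalph}\label{ThmC}
Let $F$ be totally real and let $n\ge2$, with $(n,F)\ne(2,\Q)$. Let $\Gamma$ be a subgroup of finite index of $\SL(n,\cO_F)$, or of $\mathrm{Sp}(n,\cO_F)$ when $n$ is even. The least dimension of a variety carrying a birational action of $\Gamma$ that is not virtually algebraic is $n\,[F:\Q]$.
\end{theoalph}

\medskip

The proofs have two parts. In Section~\ref{Sec:growth} we show that the typical exponential growth rate of the degree along a Cartan subgroup is the support function of a polytope with at most $d$ vertices. So, if there are many factors, the growth is subexponential along one of them. This is in the spirit of the bound of Dinh and Sibony on commutative groups of automorphisms \cite{DS}. The use of Lyapunov exponents of an induced action is borrowed from the Zimmer program \cite{BFH}.

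The second part is to pass from subexponential to bounded growth. Intersection theory alone cannot do this: the group $\SL(3,\mathbb{F}_q[t])$ acts on $\p^2\times\mathbb{A}^1$ over $\mathbb{F}_q$ with linear degree growth. Following \cite{CX}, we extend the action to an analytic action of an $\ell$-adic Lie group on a polydisc. Subexponential growth yields very many points of this group at which the action takes algebraic values of small height. A transcendence argument then shows that the analytic action is algebraic (Section~\ref{Sec:criterion}).

Section~\ref{Sec:lattices} checks the hypotheses of this criterion for arithmetic groups. The $S$-arithmetic subgroups of $\SL(2,\Q)$ act on trees and do not have Property FW. For them we apply the criterion to a solvable subgroup instead (Section~\ref{Sec:solvable}).

\begin{rem}
All our groups are countable, so $\C$ can be replaced by any algebraically closed field of characteristic zero. We may and do assume that $X$ is smooth.
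\end{rem}

\section{Growth of degrees along a lattice}\label{Sec:growth}

\subsection{Inequalities between degrees}

We use Siu's inequality \cite[Theorem 2.2.15]{La}. If $A$ is nef and $B$ is nef and big on a projective variety of dimension $d$, then
\begin{equation}\label{Eq:Siu}
tB-A\ \text{ is big for every rational }\ t>d\,\frac{(A\cdot B^{d-1})}{(B^d)}.
\end{equation}
As in \cite{Da}, it gives $\deg(fg)\le d\deg f\deg g$. The Khovanskii--Teissier inequalities give $\deg f^{-1}\le(\deg f)^d$. Hence the function $w(f)=\log(3d\deg f)$ satisfies
$$w(f)\ge1,\qquad w(fg)\le w(f)+w(g),\qquad w(f^{-1})\le d\,w(f).$$

\begin{lem}\label{Lem:dom}
Let $f_0,\dots,f_d\in\Bir(X)$. There is an index $j$ such that
$$\deg(f_jg)\le d^{d+1}\max_{i\ne j}\deg(f_ig)\qquad\text{for all }g\in\Bir(X).$$
\end{lem}

\begin{proof}
On a common resolution, the divisors $H_i=f_i^*H$ are nef and big. Choose indices $i_1,\dots,i_d$, not necessarily distinct, for which $M=(H_{i_1}\cdots H_{i_d})$ is maximal. Let $j$ be different from all of them, and put $B=H_{i_1}+\dots+H_{i_d}$. Then $(B^d)\ge M>0$ and $(H_j\cdot B^{d-1})\le d^{d-1}M$. By \eqref{Eq:Siu}, the divisor $d^dB-H_j$ is pseudo-effective. Pull it back by $g$ and intersect with $H^{d-1}$.
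\end{proof}

Let $\Gamma$ be a finitely generated group with a birational action $\rho$, and write $w(\gamma)$ for $w(\rho(\gamma))$. The letter $\Sigma$ will always denote a finite symmetric generating set of $\Gamma$. We set
$$|\gamma|_\Sigma=\min\big\{w(\sigma_1)+\dots+w(\sigma_n)\ \big\vert\ n\ge1,\ \sigma_i\in\Sigma,\ \gamma=\sigma_n\cdots\sigma_1\big\}.$$
This function is subadditive, and $|\gamma^{-1}|_\Sigma\le d\,|\gamma|_\Sigma$. A minimising product has at most $|\gamma|_\Sigma$ factors. As $\Sigma$ increases to $\Gamma$, the number $|\gamma|_\Sigma$ decreases to $w(\gamma)$.

\subsection{The Lyapunov polytope}

Suppose that $\Gamma$ is a lattice in a second countable locally compact group $G$. Let $\mu$ be the invariant probability measure on $\Omega=G/\Gamma$. A Borel fundamental domain $\mathcal F\subset G$ gives a section $\omega\mapsto\widetilde\omega$ and a cocycle $\beta\colon G\times\Omega\to\Gamma$:
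$$g\,\widetilde\omega=\widetilde{g\omega}\;\beta(g,\omega),\qquad\beta(gg',\omega)=\beta(g,g'\omega)\,\beta(g',\omega).$$
We assume that the word length of $\beta(g,\cdot)$ is integrable for every $g$. For a cocompact lattice, any relatively compact $\mathcal F$ has this property. For an $S$-arithmetic lattice of higher rank, a suitable $\mathcal F$ exists by \cite[\S2]{Sh}, which is based on \cite{LMR}. Put
$$L(g)=\int_\Omega w(\beta(g,\omega))\,d\mu(\omega),\qquad L_\Sigma(g)=\int_\Omega|\beta(g,\omega)|_\Sigma\,d\mu(\omega).$$
These functions are finite, measurable and subadditive on $G$. They are therefore bounded on compact sets.

\begin{pro}\label{Pro:polytope}
Let $A\simeq\Z^r$ be a subgroup of $G$ acting ergodically on $\Omega$, written additively, and put $\lambda(a)=\lim_{n\to+\infty}L(na)/n$.
\begin{enumerate}
\item There is a polytope $P\subset\mathrm{Hom}(A,\R)$, containing $0$ and having at most $d$ vertices, such that $\lambda(a)=\max_{\chi\in P}\chi(a)$.
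\item For every $\eps>0$ there is a set $\Sigma$ such that $L_\Sigma(a)\le\lambda(a)+\eps\|a\|+O(1)$ on $A$.
\end{enumerate}
\end{pro}

\begin{proof}
The function $\lambda$ is non-negative, subadditive and positively homogeneous. It extends to a Lipschitz function on $\R^r$, which is the support function of a compact convex set $P$ containing $0$. Since $\lambda(-a)\le d\lambda(a)$, we have $-P\subset dP$. So, unless $P=\{0\}$, the extreme points of $P$ are non-zero and lie on distinct rays from the origin.

By Kingman's theorem, $w(\beta(na,\cdot))/n$ converges in $L^1$. For $b\in A$, the identity
$$\beta(na,b\omega)\,\beta(b,\omega)=\beta(b,(na)\omega)\,\beta(na,\omega)$$
shows that the limit is $b$-invariant. By ergodicity it is the constant $\lambda(a)$.

Suppose that $P$ has more than $d$ extreme points. Exposed points are dense among extreme points, so $P$ has distinct exposed points $\chi_0,\dots,\chi_d$. Let $b_j\in\R^r$ expose $\chi_j$. Then, for all $a\in\R^r$,
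$$\lim_{t\to+\infty}\big(\lambda(a+tb_j)-t\lambda(b_j)\big)=\chi_j(a).$$
Identify $\R^r$ with its dual by a Euclidean structure and put $a_j=\chi_j/\|\chi_j\|$, so that $\chi_j(a_j)>\chi_j(a_i)$ for $i\ne j$. After replacing the $b_j$ by large multiples, we get
\begin{equation}\label{Eq:strict}
\lambda(a_j+b_j)>\max_{i\ne j}\lambda(a_i+b_j)\qquad\text{for }j=0,\dots,d.
\end{equation}
By continuity and homogeneity, we can find vectors $a_j,b_j$ in $A$ satisfying \eqref{Eq:strict}.

Set $f_i=\rho(\beta(na_i,\omega))$ and $g_j=\rho(\beta(nb_j,(-nb_j)\omega))$. By the cocycle relation, $w(f_ig_j)/n$ tends in probability to $\lambda(a_i+b_j)$. For large $n$ and suitable $\omega$, the inequalities \eqref{Eq:strict} contradict Lemma~\ref{Lem:dom}. This proves (1).

For (2), fix $\Sigma_0$. There is a constant $C_0$ such that $L_\Sigma(a)\le C_0(\|a\|+1)$ for all $\Sigma\supset\Sigma_0$. Choose a finite set of non-zero vectors $b\in A$ such that every $a\in A$ can be written as $nb+a'$, with $n\ge0$ and $\|a'\|\le\eps\|a\|+O(1)$. Replacing them by multiples, we may assume that $L(b)<\lambda(b)+\eps\|b\|$. By dominated convergence, the same inequalities hold for $L_\Sigma$ if $\Sigma\supset\Sigma_0$ is large. Then
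$$L_\Sigma(a)\le nL_\Sigma(b)+L_\Sigma(a')\le\lambda(a)+C_1\eps\|a\|+O(1),$$
where $C_1$ does not depend on $\eps\le1$.
\end{proof}

\section{A criterion for bounded degrees}\label{Sec:criterion}

In this section $\ell$ is a prime, $W$ is the ring of integers of a finite unramified extension of $\Q_\ell$, and $h$ is the absolute logarithmic height.

\subsection{Analytic functions with many values of small height}

The next lemma is an instance of Schneider's method. Compare \cite{Se1} in the $\ell$-adic setting and \cite{BP} in the real one.

\begin{lem}\label{Lem:Schneider}
Let $f_0,\dots,f_n$ be power series in $n$ variables over $W[1/\ell]$ converging on $\Z_\ell^n$, and let $D\ge1$. Assume that for every $\eps>0$ and all large $m$, each class of $\Z_\ell^n$ modulo $\ell^m$ contains a point $t$ such that the $f_i(t)$ lie in a number field of degree at most $D$ and satisfy $h(f_i(t))\le e^{\eps m}$. Then $f_0,\dots,f_n$ are algebraically dependent over $\Q$.
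\end{lem}

\begin{proof}
After multiplying the variables and the functions by powers of $\ell$, we may assume that the coefficient of $t^\alpha$ in each $f_i$ lies in $\ell^{|\alpha|}W$. The series with this property form a ring. Modulo $\ell^M$ they are polynomials of degree less than $M$, so they fall into at most $q^{M^{n+1}}$ classes, where $q=\#(W/\ell W)$.

Let $\delta$ be a large integer. There are $2^{\delta^{n+2}}$ polynomials in $n+1$ variables, of degree less than $\delta$ in each, with integer coefficients in $[0,2^\delta)$. By the pigeonhole principle, there is a non-zero difference $P$ of two of them such that $\Phi=P(f_0,\dots,f_n)$ satisfies
\begin{equation}\label{Eq:Siegel}
M:=\min_{t\in\Z_\ell^n}v_\ell(\Phi(t))\ge c\,\delta^{(n+2)/(n+1)},
\end{equation}
with $c>0$ independent of $\delta$. We show that $\Phi=0$ if $\delta$ is large enough.

Otherwise $M$ is finite. Let $m$ be the least integer with $\ell^m>M$. Modulo $\ell^{M+1}$, the series $\Phi$ agrees with a polynomial $Q$ of degree at most $M$. The polynomial $\ell^{-M}Q$ maps $\Z_\ell^n$ into $W$. Hence it is a $W$-linear combination of products $\binom{t_1}{k_1}\cdots\binom{t_n}{k_n}$ with all $k_i<\ell^m$. By Lucas' theorem, its value modulo $\ell$ depends only on $t$ modulo $\ell^m$. So $v_\ell(\Phi(t))=M$ on a whole class modulo $\ell^m$.

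Fix $\eps<\frac1{2(n+2)}$ and choose $t$ in this class as in the hypothesis. Note that $e^{\eps m}\le(\ell M)^{2\eps}$. Liouville's inequality for the non-zero algebraic number $\Phi(t)$, followed by \eqref{Eq:Siegel}, gives
$$M\log\ell\le D\,h(\Phi(t))\le C\,\delta\,M^{2\eps}\le C'M^{\frac{n+1}{n+2}+2\eps},$$
with $C,C'$ independent of $\delta$. This is impossible when $\delta$, and hence $M$, is large.
\end{proof}

\subsection{Charts and heights}

Let $\Gamma$ be a finitely generated group with a birational action $\rho$. Let $k\subset\C$ be a finitely generated field over which $X$, $H$ and the elements of $\rho(\Gamma)$ are defined. Then $\Gamma$ acts on $K=k(X)$ by pull-back.

By a \emph{chart} we mean the local ring $(\cO,\m)$ of a closed point on an integral scheme $\mathcal U$, smooth and of finite type over $\Z$, with function field $K$. Any choice of $k$ is allowed. If $\ell$ is the residue characteristic, then
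$$\m=(\ell,z_1,\dots,z_s),\qquad\widehat\cO=W[[z_1,\dots,z_s]],$$
where $z=(z_1,\dots,z_s)$ is a transcendence basis of $K$ over $\Q$. Shrinking $\mathcal U$, we assume that it is affine and that $z\colon\mathcal U\to\mathbb A^s_\Z$ is \'etale.

For $\tau\in\Z_\ell^s$, let $x_\tau\in\mathcal U(W)$ be the point given by $z=\ell\tau$. If $\tau\in\Z^s$, this point is algebraic, of degree bounded independently of $\tau$.

An automorphism $g$ of $\widehat\cO$ that is trivial modulo $\m^3$ is $W$-linear. In the coordinates $\tau$, it induces a self-map $\Phi_g$ of $W^s$ given by convergent power series and congruent to the identity modulo $\ell^2$. The interpolation theorem of Bell and Poonen \cite{Bel,Po} then says:
\begin{equation}\label{Eq:BP}
(t,\tau)\mapsto\Phi_g^t(\tau),\quad t\in\mathbb N,\ \text{ is given by series in the Tate algebra }W\langle t,\tau\rangle.
\end{equation}

The following lemma bounds heights in terms of degrees, as in \cite{Mz} for the iterates of one map. It is important that the constant $2$ in the exponent does not depend on $\Sigma$.

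\begin{lem}\label{Lem:heights}
Fix a chart $\cO$, an element $\varphi\in\cO$ and a set $\Sigma$. There is a constant $C$ with the following property. If $\gamma\in\Gamma$ preserves $\cO$ and $m\ge1$, then every class of $\Z^s$ modulo $\ell^m$ contains a point $\tau$ such that
$$h(\tau)\le C\,(m+|\gamma|_\Sigma)\qquad\text{and}\qquad h\big((\gamma^*\varphi)(x_\tau)\big)\le C\,(m+|\gamma|_\Sigma)\,e^{2|\gamma|_\Sigma}.$$
\end{lem}

\begin{proof}
Below, $C$ denotes constants independent of $\gamma$ and $m$. Let $B$ be a projective variety over $\Q$ with function field $k$, and let $H_B$ be very ample on $B$. Embed $X$ in $\p^N_k$ by $H$, and let $Y$ be its closure in $\p^N\times B$, with projection $\pi\colon Y\to B$. The divisor $H_Y=\cO(1)+\pi^*H_B$ is very ample. Let $h_Y\ge1$ be a corresponding height on $Y(\overline\Q)$.

Let $\sigma\in\Sigma$. By \eqref{Eq:Siu}, the divisor $e^{w(\sigma)}H_Y-\sigma^*H_Y$, on the graph of $\sigma$, is big on the generic fibre over $B$. After adding a large multiple of $\pi^*H_B$, it has a positive multiple with a non-zero section. So there is a dense open set $V\subset Y$ on which every $\sigma\in\Sigma$ is defined and satisfies
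\begin{equation}\label{Eq:height}
h_Y(\sigma y)\le e^{w(\sigma)}h_Y(y)+C\big(1+h_{H_B}(\pi y)\big).
\end{equation}

We shrink $V$ so that it is also an open subset of $\mathcal U_\Q$, the function $\varphi$ is regular on it, and
$$h(\varphi(y))\le C\,h_Y(y),\qquad h_Y(y)\le C\,(1+h(z(y)))\qquad\text{on }V(\overline\Q).$$
The last inequality is possible because $z$ is generically finite. We may further assume that $V=\{\Theta\ne0\}$ for a form $\Theta$ in the embedding given by $H_Y$, and that each $\sigma\in\Sigma$ is given by forms without common zero on $V$.

Write $\gamma=\sigma_n\cdots\sigma_1$ with $\sum w(\sigma_i)=|\gamma|_\Sigma$, so that $n\le|\gamma|_\Sigma$. Call $y$ \emph{good} if $y,\sigma_1y,\dots,\sigma_n\cdots\sigma_1y$ all lie in $V$. Since $\pi$ is invariant, \eqref{Eq:height} gives, for good $y$,
$$h_Y(\gamma y)\le(1+Cn)\,e^{|\gamma|_\Sigma}\,h_Y(y)\le C\,e^{2|\gamma|_\Sigma}\,h_Y(y).$$

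The product of the forms $\Theta\circ\sigma_i\circ\dots\circ\sigma_1$, for $0\le i\le n$, has degree at most $C^n$ and is not identically zero on $Y$. Every point at which it does not vanish is good. By B\'ezout's inequality, the image under $z$ of the points of $\mathcal U(\overline\Q)$ that are not good lies in a hypersurface of $\mathbb A^s$ of degree $E\le C^n$.

This hypersurface cannot contain a grid $\ell\tau_0+\ell^{m+1}\{0,\dots,E\}^s$. So each class modulo $\ell^m$ contains a point $\tau$ with $h(\tau)\le C(m+n)$ such that $x_\tau$ is good. The required estimates follow.
\end{proof}

\subsection{The criterion}

Let $\bM\subset\GL(N)$ be an algebraic $\Q$-group, and let $\cG\subset\GL(N,\Z_\ell)$ be a compact open subgroup of $\bM(\Q_\ell)$. Write $\cG_m$ for the subgroup of its elements that are trivial modulo $\ell^m$.

\begin{pro}\label{Pro:criterion}
Let $\Gamma$ be a finitely generated group with a birational action $\rho$. Let $\Delta$ be a subgroup of $\Gamma$, identified with a subgroup of $\bM(\Q)\cap\cG$ that is dense in $\cG$. Assume that:
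\begin{itemize}
\item[(i)] $\Delta$ preserves a chart $(\cO,\m)$ of residue characteristic $\ell$, and for every $j$ there is an $m$ such that $\Delta\cap\cG_m$ acts trivially on $\cO/\m^j$;
\item[(ii)] for every $\eps>0$ there are $\Sigma$ and $C$ such that, for all large $m$, each class of $\cG/\cG_m$ contains a matrix $\gamma\in\Delta$ with $|\gamma|_\Sigma\le\eps m$ and $h(\gamma)\le Cm$.
\end{itemize}
Then $\rho$ is bounded on $\Delta$.
\end{pro}

\begin{proof}
By (i), the action of $\Delta$ extends to a continuous action of $\cG$ on $\widehat\cO$. Let $n=\dim\bM$. Choose $g_1,\dots,g_n\in\cG$ close to the identity, acting trivially modulo $\m^3$, whose logarithms form a basis of the Lie algebra. The map
$$t\mapsto g(t)=g_1^{t_1}\cdots g_n^{t_n}$$
is an analytic, bi-Lipschitz bijection from a small ball $\mathcal B\subset\Z_\ell^n$ around $0$ onto a neighbourhood of $1$ in $\cG$. Shrinking $\mathcal B$, we can choose $n$ matrix entries $y=(y_1,\dots,y_n)$ that are analytic coordinates on $g(\mathcal B)$.

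Fix $\varphi\in\cO$. By \eqref{Eq:BP} and continuity, $\Psi(t,\tau)=(g(t)^*\varphi)(x_\tau)$ is a convergent power series on $\mathcal B\times\Z_\ell^s$. Consider the $n+s+1$ functions
$$y_1(g(t)),\dots,y_n(g(t)),\quad\tau_1,\dots,\tau_s,\quad\Psi(t,\tau)$$
of $n+s$ variables. There is a constant $c$ such that, for large $m$, the image under $g$ of a class of $\mathcal B$ modulo $\ell^m$ contains a class modulo $\cG_{m+c}$.

Given a class of $(t,\tau)$ modulo $\ell^m$, choose $\gamma=g(t)$ by (ii), and then $\tau$ by Lemma~\ref{Lem:heights}. At this point our functions take values in a number field of bounded degree, and their heights are at most $e^{3\eps m}$ for large $m$. By Lemma~\ref{Lem:Schneider}, they satisfy a non-zero polynomial relation $P_\varphi$ over $\Q$. An element of $\widehat\cO[1/\ell]$ vanishing at all the points $x_\tau$ is zero. Hence
$$P_\varphi\big(y(\gamma),\,z/\ell,\,\gamma^*\varphi\big)=0\quad\text{in }K,\qquad\text{for all }\gamma\in\Delta\cap g(\mathcal B).$$

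Write the affine coordinates of $X$, in the embedding given by $H$, as quotients of finitely many elements $\varphi\in\cO$. Since $y$ is a system of coordinates, there is a non-empty open set $\mathcal V\subset g(\mathcal B)$ such that $P_\varphi(y(g),\cdot,\cdot)$ is a non-zero polynomial for all $g\in\mathcal V$ and all these $\varphi$.

The $z_i$ are algebraically independent. So, for $\gamma\in\Delta\cap\mathcal V$, the function $\gamma^*\varphi$ is a root of a non-zero polynomial whose coefficients are polynomials in $z$ of bounded degree. Its polar divisor on $X$ is at most the zero divisor of the leading coefficient plus the polar divisors of all the coefficients. It therefore has bounded degree. The degree of $\rho(\gamma)$ is at most the sum of the degrees of the polar divisors of its affine coordinates, so $\rho$ is bounded on $\Delta\cap\mathcal V$.

Finally, finitely many translates of $\Delta\cap\mathcal V$ cover $\Delta$.
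\end{proof}

\section{Actions of arithmetic groups}\label{Sec:lattices}

In this section $\Gamma$ is an $S$-arithmetic group of higher rank and $\rho\colon\Gamma\to\Bir(X)$ is a homomorphism. We put $G_v=\bG(F_v)$ and $G=\prod_{v\in S'}G_v$. We begin with a standard reduction.

\begin{lem}\label{Lem:Weil}
If $\rho$ is bounded, then it is virtually algebraic.
\end{lem}

\begin{proof}
By Weil's regularisation theorem, a group of bounded degree is birationally conjugate to a subgroup of an algebraic group acting on a projective variety (\cite{We}; \emph{see} also \cite{HZ,Ca2}). The subgroups of finite index of $\Gamma$ have finite abelianisation \cite{Mar}. By Chevalley's structure theorem, one of them is therefore sent into a linear algebraic subgroup. By superrigidity \cite[Chapter VIII]{Mar}, this representation agrees on a subgroup of finite index with a morphism of algebraic groups defined on $\bG'(\C)$.
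\end{proof}

From now on in this section, $\Gamma$ has Property FW and finite congruence kernel. We check the hypotheses of Proposition~\ref{Pro:criterion} with $\bM=\bG'$. The first one follows from the method of \cite{CX}.

\begin{lem}\label{Lem:chart}
There are a prime $\ell$ and a subgroup $\Delta\subset\Gamma$ of finite index, dense in a compact open subgroup $\cG\subset\bG'(\Q_\ell)$, for which condition {\rm(i)} holds.
\end{lem}

\begin{proof}
A group of birational transformations with Property FW is conjugate to a group of automorphisms of a variety $U$, not necessarily complete \cite{LU,Co4}. Replace $U$ by its smooth locus. Since $\Gamma$ is finitely generated, $U$ and the action descend to an integral scheme $\mathcal U$ of finite type over a finitely generated subring of $\C$. After localising this ring, $\mathcal U$ is smooth over $\Z$ and the primes lying below $S$ are invertible on it.

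Let $(\cO,\m)$ be the local ring of a closed point of $\mathcal U$, and let $\ell$ be its residue characteristic. Only finitely many closed points have a residue field of given size. So the subgroup $\Gamma_1$ that fixes our point and acts trivially on $\cO/\m^3$ has finite index.

Let $\mathcal P$ be the closure of the image of $\Gamma_1$ in $\Aut(\widehat\cO)$. If an automorphism is trivial modulo $\m^j$, with $j\ge2$, its $\ell$-th power is trivial modulo $\m^{j+1}$. Hence $\mathcal P$ is a pro-$\ell$ group. It is torsion-free by \eqref{Eq:BP}, since a periodic convergent power series in $t$ is constant.

By strong approximation and the finiteness of the congruence kernel, $\Gamma_1$ has a subgroup $\Delta$ of finite index whose profinite completion is a product $\prod_{v\notin S}K_v$ of compact open subgroups $K_v\subset\bG(F_v)$. If $v\nmid\ell$, then $K_v$ has an open pro-$p$ subgroup with $p\ne\ell$. Its image in $\mathcal P$ is thus finite, hence trivial. So the action of $\Delta$ on $\widehat\cO$ extends continuously to $\cG=\prod_{v\mid\ell}K_v$. Shrinking $\Delta$, we may assume that $\cG\subset\GL(N,\Z_\ell)$.
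\end{proof}

We now apply Section~\ref{Sec:growth} to the lattice $\Delta\subset G$. For $v\in S'$, choose a maximal $F_v$-split torus and an element $\varpi_v\in F_v^*$ of absolute value different from $1$. Let $A_v\subset G_v$ be the group of values at $\varpi_v$ of the cocharacters of this torus, and put $A=\prod_{v\in S'}A_v$. The lattice $\Delta$ is irreducible, so $A$ acts ergodically on $G/\Delta$ by the Howe--Moore theorem. Let $\lambda$ and $P$ be given by Proposition~\ref{Pro:polytope}.

\begin{pro}\label{Pro:gap}
If $\lambda$ vanishes on $A_v$ for one place $v\in S'$, then $\rho$ is bounded.
\end{pro}

\begin{proof}
It suffices to check condition (ii), taking $\Delta$ itself as the finitely generated group.

Let $\nu$ be a symmetric probability measure on $G_v$ with a continuous, compactly supported density, positive at $1$, whose support generates $G_v$. We use Property $(\tau)$, proved in general by Clozel \cite{Cl}. It gives $\theta<1$ such that, for every $S$-congruence subgroup $\Lambda$ of $\bG(F)$, convolution by $\nu$ has norm at most $\theta$ on the functions of mean zero in $L^2(G/\Lambda)$.

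Let $\gamma_n\in\Delta$ be the random element $\beta(g,\omega)$, where $(g,\omega)$ has law $\nu^{*n}\otimes\mu$. We first show that it is spread out in $Q_m=\cG/\cG_m$.

Let $\Lambda$ be the closure of $\Delta$ in the $S$-congruence topology of $\bG(F)$. Put $\iota=[\Lambda:\Delta]$ and $\Lambda_m=\Lambda\cap\cG_m$. Normalise Haar measure so that $\mathcal F$ has measure $1$; then $G/\Lambda_m$ has measure $\#Q_m/\iota$. For $\gamma\in\Delta$, let $u_\gamma$ be the function on $G/\Lambda_m$ that counts the points of $\mathcal F\gamma$ in each coset. It has integral $1$ and is bounded by $\iota$. Therefore
$$\mathrm{Prob}(\gamma_n\in\gamma\,\cG_m)\le\langle\nu^{*n}*u_1,u_\gamma\rangle\le\frac{\iota}{\#Q_m}+\iota\,\theta^n.$$
Since $\#Q_m\le\ell^{N^2m}$, there is an integer $\kappa$ such that the right-hand side is at most $2\iota/\#Q_m$ when $n=\kappa m$.

Now let $\eta>0$. By the Cartan decomposition, every element of the support of $\nu^{*n}$ has the form $c_1ac_2$, with $c_1,c_2$ in a fixed compact set, $a\in A_v$ and $\|a\|=O(n)$. By Proposition~\ref{Pro:polytope}(2), there is a set $\Sigma$ such that the expectation of $|\gamma_n|_\Sigma$ is at most $\eta n$ for large $n$. With probability at least $1/2$, we then have $|\gamma_{\kappa m}|_\Sigma\le2\eta\kappa m$. The elements satisfying this inequality occupy at least $\#Q_m/(4\iota)$ classes.

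Add to these classes their inverses, the identity and the classes of the elements of $\Sigma$. We obtain a symmetric generating set of $Q_m$ of density at least $1/(4\iota)$. Its Cayley graph has diameter at most $12\iota$, because the balls of radius $1$ centred at every third vertex of a geodesic are disjoint. So, for large $m$, each class contains an element $\gamma\in\Delta$ with
$$|\gamma|_\Sigma\le24\,\iota\,d\,\kappa\,\eta\,m.$$
Such an element is a product of $O(m)$ matrices from $\Sigma$, so $h(\gamma)=O(m)$. As $\iota$ and $\kappa$ do not depend on $\eta$, this proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
Suppose that $\rho$ is not virtually algebraic. By Lemma~\ref{Lem:Weil} and Proposition~\ref{Pro:gap}, $\lambda$ is non-zero on every $A_v$.

The product of the relative Weyl groups acts on $A$ through conjugations in $G$. Each such conjugation changes $L$ by a bounded amount, so it preserves $\lambda$ and permutes the vertices of $P$. For a non-zero vertex $\chi$, let $S_\chi$ be the set of places $v$ such that $\chi|_{A_v}\ne0$. Since $m_v\ge2$, the orbit of $\chi$ has at least
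$$\prod_{v\in S_\chi}m_v\ge\sum_{v\in S_\chi}m_v$$
elements. The sets $S_\chi$ cover $S'$, and $P$ has at most $d$ vertices. This gives (1).

The maximum of $w$ on the ball of radius $n$ is a subadditive function of $n$. If (2) failed, this maximum would be $o(n)$. The mean word length of $\beta(na,\cdot)$ is $O(n)$, so we would get $\lambda=0$, a contradiction.
\end{proof}

\section{Actions of solvable groups}\label{Sec:solvable}

Let $p_1,\dots,p_d$ be distinct primes, where $d=\dim X$, and let $M$ be their product. In this section
$$\Gamma=\Z[1/M]\rtimes\Z^d,$$
where $a\in\Z^d$ acts by multiplication by $p_1^{2a_1}\cdots p_d^{2a_d}$. We write $u^r$ for the element $r\in\Z[1/M]$ of $\Gamma$.

\begin{pro}\label{Pro:solvable}
For every birational action $\rho$ of $\Gamma$ on $X$, there is a prime $p\in\{p_1,\dots,p_d\}$ such that $\rho$ is bounded on $\{u^r\mid r\in\Z[1/p]\}$.
\end{pro}

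The regularisation theorem used in Lemma~\ref{Lem:chart} does not apply here. We replace it by the following lemma. Counting the points over a finite field at which many birational maps are defined is an idea used in \cite{Co1}.

\begin{lem}\label{Lem:finite}
Let $Y$ be a smooth, geometrically integral projective variety over a finite field, with a very ample divisor. There is a constant $c$ with the following property. If $f\in\Bir(Y)$ satisfies $\deg f^j\le D$ for $0\le j\le N$, and $N\ge(2D)^c$, then $f$ has finite order.
\end{lem}

\begin{proof}
Let $\ell$ be the characteristic and $d$ the dimension of $Y$. The letter $C$ denotes constants depending only on $Y$ and its embedding.

The affine coordinates of $f^j$ have polar divisors of degree at most $D$. Choose affine coordinates $\psi_1,\dots,\psi_d$ on $Y$ with $d\psi_1\wedge\dots\wedge d\psi_d\ne0$. The pull-back of this form by $f^j$ has poles of degree at most $CD$, hence zeros of degree at most $CD$. So, outside a divisor of degree at most $CD$, the birational map $f^j$ is defined and \'etale, and is thus a local isomorphism.

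By the Lang--Weil estimate, there is an extension $\mathbb F_q$ of the base field, with $q\le CD$, such that each of these divisors contains at most half of $Y(\mathbb F_q)$. Hence there is a point $x\in Y(\mathbb F_q)$ at which at least $N/2$ of the maps $f^j$, $0\le j\le N$, are local isomorphisms.

The pair formed by $f^j(x)$ and the differential of $f^j$ at $x$ takes at most $T=Cq^{d+d^2}$ values. If $c$ is large, two of these indices give the same pair and differ by some $n_1$ with $0<n_1\le4T$. Then $f^{n_1}$ induces an automorphism $\sigma$ of the local ring $(\cO_x,\m_x)$ that is trivial modulo $\m_x^2$.

The operator $\sigma-1$ maps $\m_x^i$ into $\m_x^{i+1}$ for all $i\ge0$. If $n$ is a power of $\ell$, then $\sigma^n-1=(\sigma-1)^n$ maps $\cO_x$ into $\m_x^n$. Take $2D<n\le2\ell D$; for large $c$ we have $nn_1\le N$. Let $\psi$ be a coordinate of a standard affine chart containing $x$. The function $\psi\circ f^{nn_1}-\psi$ has a polar divisor of degree at most $2D$, and vanishes at $x$ to order greater than $2D$. It is therefore zero, and $f^{nn_1}$ is the identity.
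\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pro:solvable}]
\emph{Step 1: elements of small degree.} Put $\mathbb V=\R\times\prod_i\Q_{p_i}$. The group $\Gamma$ is a cocompact lattice in $G=\mathbb V\rtimes\Z^d$, with fundamental domain $\mathcal F=[0,1)\times\prod_i\Z_{p_i}$. The subgroup $A=\Z^d$ acts on $G/\Gamma=\mathbb V/\Z[1/M]$ by group automorphisms. This action is ergodic, since no non-trivial character has a finite orbit.

The polytope of Proposition~\ref{Pro:polytope} contains $0$ and has at most $d$ vertices, so it lies in a linear hyperplane. Hence $\lambda$ vanishes on a line of $\R^d$. Choose $i$ such that the $i$-th coordinate is not identically zero on this line, and put $p=p_i$. For each $k\ge1$, choose $a^{(k)}\in A$ at bounded distance from the line, with $i$-th coordinate at least $k$ and norm $O(k)$.

Let $r\in p^{-k}\Z\cap[0,1]$. Let $y\in\mathbb V$ have component $r$ in $\Q_p$ and $0$ elsewhere. Conjugation by $a^{(k)}$ sends $y$ into the compact group $\Z_p$, so
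$$L_\Sigma(y)\le L_\Sigma(a^{(k)})+L_\Sigma(-a^{(k)})+O(1).$$
On the other hand, $\beta(y,\omega)$ is always $u^r$ or $u^{r-1}$, so $|u^r|_\Sigma\le L_\Sigma(y)+O(1)$. By Proposition~\ref{Pro:polytope}(2), for every $\eps>0$ there is a set $\Sigma$ such that
\begin{equation}\label{Eq:slow}
w(u^r)\le|u^r|_\Sigma\le\eps k\qquad\text{for all large }k\text{ and all }r\in p^{-k}\Z\cap[0,1].
\end{equation}

\emph{Step 2: reduction to a finite field.} Choose a finitely generated ring $R\subset\C$, smooth over $\Z$ and containing $1/M$, and a smooth projective model $\mathcal X\to\mathrm{Spec}\,R$ of $(X,H)$ with geometrically integral fibres. We may assume that each generator of $\Gamma$ acts as an isomorphism between open subsets of $\mathcal X$ that are dense in every fibre. The same then holds for all elements of $\Gamma$.

Let $b$ be a closed point of $\mathrm{Spec}\,R$, of residue characteristic $\ell$. The group $\Gamma$ acts birationally on the fibre $\mathcal X_b$. Degrees do not increase under this reduction, since the specialisation of a graph is an effective cycle containing the graph of the reduction.

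By \eqref{Eq:slow}, for large $k$ Lemma~\ref{Lem:finite} applies to the reduction of $u^{1/p^{2k}}$, with $N=p^{2k}$. So this reduction has finite order, say $n_0$. All the elements $u^{1/p^{2k}}$, $k\ge0$, are conjugate in $\Gamma$. Hence the group
$$\Delta=\{u^r\mid r\in n_0\Z[1/p]\}$$
acts trivially on $\mathcal X_b$.

\emph{Step 3: an invariant chart.} Choose a closed point of $\mathcal X_b$ at which $u^{n_0}$ is a local automorphism of $\mathcal X$, and let $(\cO,\m)$ be its local ring on $\mathcal X$. Let $\fp\subset\cO$ be the prime ideal of $\mathcal X_b$. It contains $\ell$, and is generated by elements of $R$ forming part of a regular system of parameters. In particular, $\fp^j\cO_\fp\cap\cO=\fp^j$.

The group $\Delta$ acts on $\cO_\fp$, trivially on $R$ and on the residue field. So, for $\sigma\in\Delta$, the operator $\sigma^*-1$ raises the $\fp$-adic order by at least one. By the binomial formula and induction, $\sigma^{\ell^j}$ acts trivially modulo $\fp^j\cO_\fp$.

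Since $\ell\ne p$, every $\gamma\in\Delta$ is the product of a power of $u^{n_0}$ and of an $\ell^j$-th power in $\Delta$. Thus, for $\varphi\in\cO$, we have $\gamma^*\varphi\in\cO+\fp^j\cO_\fp$ for every $j$. Write $\gamma^*\varphi=\varphi_1/\varphi_2$ with $\varphi_1,\varphi_2\in\cO$ and $\varphi_2\notin\fp$. Then $\varphi_1\in\varphi_2\cO+\fp^j$ for every $j$, and Krull's intersection theorem gives $\gamma^*\varphi\in\cO$. So $\Delta$ preserves $\cO$, and its $\ell^j$-th powers act trivially on $\cO/\m^j$.

This is condition (i) of Proposition~\ref{Pro:criterion}, where $\bM$ is the additive group and $\cG=n_0\Z_\ell$. If $k$ is the least integer with $p^k\ge\ell^m$, the numbers $n_0r$, for $r\in p^{-k}\Z\cap[0,1]$, represent all classes of $\cG/\cG_m$ and have height $O(m)$. So \eqref{Eq:slow} gives condition (ii). Hence $\rho$ is bounded on $\Delta$, which has finite index in $\Z[1/p]$.
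\end{proof}

\section{Applications}\label{Sec:applications}

\subsection{Groups of rational points}\label{Sub:rational}

We need the following known facts.
\begin{enumerate}
\item[(a)] An $S$-arithmetic group has Property FW if one of the factors $G_v$, $v\in S'$, has Property (T) and none of them is non-archimedean of rank one \cite{Co2}.
\item[(b)] For the groups $\bG$ of Theorem~\ref{ThmA}, the $S$-congruence kernel is finite if the total rank is at least $2$, $S$ contains a finite place, and $\bG$ is isotropic at all finite places of $S$. This is due to many authors; \emph{see} the survey \cite{PR}.
\item[(c)] Every non-central normal subgroup of $\bG(F)$ has finite index \cite{Mar}. For the groups of Theorem~\ref{ThmA}, it is equal to $\bG(F)$ \cite[\S\S3.4--3.5]{PR}.
\end{enumerate}

\begin{lem}\label{Lem:comm}
Let $\rho$ be a birational action of $\bG(F)$ that is bounded on one $S$-arithmetic subgroup of higher rank. Then $\rho$ is algebraic on a non-central normal subgroup of $\bG(F)$.
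\end{lem}

\begin{proof}
By Lemma~\ref{Lem:Weil}, after a change of model, $\rho$ agrees on some $S$-arithmetic subgroup $\Gamma$ with an algebraic action $\alpha$ of $\bG'(\C)$. Let $g\in\bG(F)$. The two rational actions
$$x\mapsto\rho(g)\,\alpha(x)\,\rho(g)^{-1}\qquad\text{and}\qquad x\mapsto\alpha(gxg^{-1})$$
of $\bG'(\C)$ agree on $\Gamma\cap g^{-1}\Gamma g$, which is Zariski dense. So they are equal, and $\vartheta(g)=\alpha(g)^{-1}\rho(g)$ centralises the image of $\alpha$. It follows that $\vartheta$ is a homomorphism. Its kernel contains $\Gamma$, and $\rho=\alpha$ on this kernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
By Lemma~\ref{Lem:comm} and (c), it is enough to find an $S$-arithmetic subgroup of higher rank on which the action $\rho$ is bounded.

Suppose first that $\bG$ has absolute rank at least $2$. It splits at infinitely many finite places. Let $S$ consist of $d$ of them together with the archimedean places. By (a) and (b), Theorem~\ref{ThmB} applies to $\bG(\cO_S)$. Since $\sum_{v\in S'}m_v>d$, the action of this group is virtually algebraic, hence bounded.

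In the remaining case, $\bG=\SL(2)$. Let $\xi_1,\dots,\xi_n$ be a basis of $\cO_F$ over $\Z$. Given $j$ and $d$ distinct primes $p_i$, with product $M$, the matrices
$$\left[\begin{array}{cc}1&r\xi_j\\0&1\end{array}\right],\quad r\in\Z[1/M],\qquad\qquad\left[\begin{array}{cc}p_i&0\\0&p_i^{-1}\end{array}\right],\quad1\le i\le d,$$
generate a copy of the group of Section~\ref{Sec:solvable}. By Proposition~\ref{Pro:solvable}, there are at most $d-1$ primes $p$ such that $\rho$ is unbounded on the unipotent group $\Z[1/p]\,\xi_j$.

Choose a prime $p$ that is not exceptional for any $j$. Then $\rho$ is bounded on the upper elementary matrices over $\cO_F[1/p]$, and by conjugation on the lower ones. Every element of $\SL(2,\cO_F[1/p])$ is a product of at most nine elementary matrices \cite{MRS}. So $\rho$ is bounded on this group, which has higher rank.
\end{proof}

\begin{rem}
For an anisotropic group of absolute rank at least $2$ not listed in Theorem~\ref{ThmA}, the same proof shows that all birational actions of $\bG(F)$ are virtually algebraic, provided that the conclusion of (b) holds for $\bG$. This is the conditional statement of the introduction. It does not include the anisotropic forms of $\SL(2)$: their $S$-arithmetic subgroups also fail to have Property FW once $S'$ contains a finite place, and we leave that case open.
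\end{rem}

\begin{cor}
Let $\bG$ be as in Theorem~\ref{ThmA}. If $\bG(F)$ has a non-trivial birational action on $X$, then $X$ is birational to $\p^1\times Z$ for some variety $Z$. In particular, $\SL(2,\Q)$ has a non-trivial birational action on $X$ if and only if $X$ is ruled.
\end{cor}

\begin{proof}
By Theorem~\ref{ThmA}, a connected linear algebraic group acts non-trivially on a model of $X$, so $X$ is ruled \cite{Mat}. Conversely, $\SL(2,\Q)$ acts on $\p^1\times Z$ through the first factor.
\end{proof}

\subsection{The critical dimension}\label{Sub:sharp}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
If $n\ge3$, the group $\Gamma$ has Property (T), and its congruence kernel is finite by \cite{BMS}. If $n=2$, the congruence kernel is finite by \cite{Se2}. In this case $\SL(2,\cO_F)$ is boundedly generated by distorted unipotent elements \cite{MRS}, so it has Property FW, as do its subgroups of finite index \cite{Co3}.

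Thus Theorem~\ref{ThmB} applies. The set $S'$ consists of $[F:\Q]$ real places, and $m_v=n$ for each of them. So every action in dimension less than $n[F:\Q]$ is virtually algebraic.

On the other hand, $\Gamma$ acts faithfully by monomial maps on the torus $\cO_F^n\otimes_\Z\C^*$, which has dimension $n[F:\Q]$. There are only finitely many monomial group automorphisms of a given degree. This action is therefore unbounded, and cannot be virtually algebraic.
\end{proof}

\subsection{Actions of $\GL(2,\Q)$}

We end with the counterpart, in any dimension, of the description in \cite{BD} of the embeddings of $\GL(2,\Q)$ into $\Bir(\p^2)$.

\begin{cor}
Let $\rho\colon\GL(2,\Q)\to\Bir(X)$ be a homomorphism. After a birational change of model, there are an algebraic action $\alpha$ of $\SL(2,\C)$ on $X$, and a homomorphism $\vartheta$ from $\{t\in\C^*\mid t^2\in\Q\}$ to the centraliser of this action in $\Bir(X)$, such that
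$$\rho(g)=\alpha(t^{-1}g)\,\vartheta(t)\qquad\text{whenever }\det g=t^2.$$
\end{cor}

\begin{proof}
Theorem~\ref{ThmA} gives $\alpha$, equal to $\rho$ on $\SL(2,\Q)$. Consider the group of pairs $(g,t)$ with $\det g=t^2$. The map $\alpha(t^{-1}g)^{-1}\rho(g)$ commutes with $\alpha(\SL(2,\Q))$, hence with $\alpha(\SL(2,\C))$ by Zariski density. It therefore depends multiplicatively on $(g,t)$. It is trivial when $t=1$, so it depends only on $t$.
\end{proof}

\end{document}
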